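\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zp}{\Z/p}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\Lp}{\mathrm L_p}
\newcommand{\pip}{\pi_1^{(p)}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}

\newtheorem{Theorem}{Theorem}
\newtheorem{Fact}{Fact}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{TheoA}{Theorem A}
\newtheorem*{TheoB}{Theorem B}
\newtheorem{Corollary}{Corollary}
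\newtheorem*{Claim}{Claim}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}

\begin{document}

\title{Realizing fundamental groups of arithmetic schemes as $p$-class tower groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Ozaki's theorem for a class of pro-$p$ groups that may be infinite. Let $k_0$ be a number field containing $\mu_p$ whose narrow class number is prime to $p$. Let $\X$ be a regular integral model, subject to conditions on its fibres, of a Galois $p$-cover of $\PP^N_{k_0}$ branched along hyperplanes. We show that the pro-$p$ fundamental group of $\X$ is the $p$-class tower group of infinitely many number fields $K$ of bounded degree, the isomorphism being induced by a point of $\X(\OO_K)$. As an application, for every regular prime $p$ and every finite set $T$ of primes we construct number fields whose $p$-Hilbert class field tower is infinite and in which every prime above $T$ splits completely in the whole tower.
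\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. We write $\Lp(K)$ for its $p$-Hilbert class field tower, that is, its maximal everywhere unramified pro-$p$ extension, and we call $\Gal(\Lp(K)/K)$ the $p$-class tower group of $K$. Which pro-$p$ groups arise in this way? Ozaki \cite{Ozaki} showed that all finite ones do. Hajir, Maire and Ramakrishna \cite{HMR} simplified his proof and bounded the degree of $K$, and Kim \cite{Kim} improved their bound. These proofs go by induction on the order of the group and enlarge the field at each step. They reach infinite groups only over fields of infinite degree.

Over a number field an infinite tower is usually studied through a finite quotient of its Galois group, which one controls with Chebotarev's theorem or computes. This can show that the group is infinite, or even mild \cite{Vogel}. It does not show that a given relation holds exactly. For instance, one can push a Frobenius element deep into the group, but that does not make it trivial.

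In this paper we prescribe the whole group in advance, as the fundamental group of a scheme of higher dimension. Relations that hold on the scheme for geometric reasons then hold exactly in the class field tower.

Throughout, $k_0$ is a number field containing $\mu_p$ whose narrow class number is prime to~$p$. We may take $k_0=\Q$ for $p=2$, and $k_0=\Q(\mu_p)$ for any regular prime $p$. More generally we may take $k_0=\Lp(\Q(\mu_p))$ whenever this is a number field. Let $U\subset\PP^N_{k_0}$, $N\geq 1$, be the complement of finitely many, and at least two, $k_0$-rational hyperplanes. Let $Y\to U$ be a connected finite \'etale Galois cover whose group $\Delta$ is a $p$-group, and let $y_0\in Y(k_0)$.

\begin{Definition}
A \emph{split model} of $(Y,y_0)$ is a regular integral scheme $\X$, separated, flat and of finite type over $\OO_{k_0}$, whose generic fibre contains $Y$ as a dense open subscheme, such that:
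\begin{itemize}
\item the action of $\Delta$ extends to $\X$, and $y_0$ extends to a point of $\X(\OO_{k_0})$;
\item $\X$ is proper over an open subset of $\Spec\OO_{k_0}$ containing the primes above $p$;
\item for every irreducible component of a closed fibre $\X_v$, its multiplicity and the degree of its field of constants over $\F_v$ are powers of $p$, and the multiplicity is $1$ if $v\mid p$.
\end{itemize}
\end{Definition}

For example, if $Y$ is a curve of positive genus whose smooth completion has split semistable reduction, then the minimal regular model is a split model. We write $\pip$ for the maximal pro-$p$ quotient of the \'etale fundamental group.

We prove:

\begin{TheoA}
Let $\X$ be a split model. There are infinitely many number fields $K\supset k_0$, of bounded degree, and points $x\in\X(\OO_K)$ such that $x$ induces an isomorphism
$$\Gal(\Lp(K)/K)\ \xrightarrow{\ \sim\ }\ \pip(\X).$$
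Moreover, let $T$ be a finite set of primes $v\nmid p$ of $k_0$ at which $\X_v$ is irreducible. With a degree bound independent of $T$, we may require that the primes of $T$ and the real places of $k_0$ split completely in $\Lp(K)/k_0$.
\end{TheoA}

\begin{TheoB}
There are an infinite pro-$p$ group $G$ and an integer $n_0$ with the following property. For every finite set $T$ of primes of $k_0$ there are infinitely many extensions $K/k_0$ of degree at most $n_0$ such that
\begin{itemize}
\item $\Gal(\Lp(K)/K)\simeq G$,
\item every prime of $K$ above $T$ or above $p$ splits completely in $\Lp(K)/K$,
\item the real places of $k_0$ and the primes of $T$ not above $p$ split completely in $K/k_0$.
\end{itemize}
\end{TheoB}

The isomorphisms between these infinite groups are not explained by a common subfield. We spell this out for $p=2$.

\begin{Corollary}\label{cor:two}
Let $T$ be a finite set of odd prime numbers. There are infinitely many pairwise linearly disjoint totally real fields $K$ of the same degree whose $2$-class tower groups are infinite and isomorphic, and such that every $\ell\in T$ splits completely in $\mathrm L_2(K)/\Q$.
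\end{Corollary}

The Fontaine--Mazur conjecture predicts that the Frobenius eigenvalues in a $p$-adic representation of a $p$-class tower group are roots of unity. The geometric origin of $G$ gives part of this prediction in every dimension.

\begin{Corollary}\label{cor:pure}
Let $K$ be one of the fields constructed in the proof of Theorem~B. In every continuous representation $\Gal(\Lp(K)/K)\to \mathrm{GL}_d(\overline{\Q}_p)$, the eigenvalues of every Frobenius element are algebraic numbers all of whose complex absolute values equal $1$.
\end{Corollary}

We now compare these statements with earlier work.
\begin{itemize}
\item Ihara \cite{Ihara} asked how many primes can split completely in an infinite unramified extension. The known constructions, including those of \cite{Cutting} and \cite{HamzaMaire} with infinitely many split primes, pass to a \emph{subextension} by killing Frobenius elements. We know of no earlier example of a finite prime that splits completely in an infinite $\Lp(K)/K$ itself. Schmidt \cite[Remark after Theorem 3]{Schmidt} raised the corresponding question for tamely ramified towers of type $K(\pi,1)$. We do not claim that our fields are of that type.
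\item Arithmetic Lefschetz theorems such as Bost's \cite{Bost} give horizontal curves whose fundamental group \emph{surjects} onto that of an arithmetic surface. A hyperplane section of a complex surface generally has a much larger fundamental group than the surface. The content of Theorem~A is the injectivity.
\item Arithmetic surfaces with a section and infinite fundamental group were found recently by Keller and Pagano \cite{KP} and by Chenal \cite{Chenal}. The surface used for Theorem~B is a superelliptic variant of their hyperelliptic ones. The idea of using only $O(g/\log g)$ bad primes in genus $g$ is theirs, and our count of relations in Proposition~\ref{prop:infinite} is Chenal's method.
\end{itemize}

Our results have two limitations. We need the field $k_0$, so we say nothing about a prime $p$ for which $\Q(\mu_p)$ has an infinite tower. We also need the hyperplanes, and we do not know whether Theorem~A holds for every regular proper arithmetic scheme.

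\smallskip
Here is the structure of the proof. Put $G=\pip(\X)$. The universal pro-$p$ cover of $\X$ is Galois over $U$, with a group $\Gamma$ that is an extension of $\Delta$ by $G$. Specializing at a suitable point $t\in U(k)$, where $k\supset k_0$, gives an extension $K/k$ and a homomorphism $\Gal(\Lp(K)/k)\to\Gamma$. In \cite{Ozaki} and \cite{HMR} the work lies in solving embedding problems. Here the geometry has solved all those we want, and our task is to obstruct all the others.

As $\Gamma$ is finitely presented, only finitely many central embedding problems need to be obstructed. Each one either gives a nonconstant Brauer class on $U$, or has a finite list of normalized solutions on $U$, all of which ramify somewhere on $\X$. In both cases the failure can be seen at a point of $U$ over a local field (Fact~\ref{fact:harari} and Proposition~\ref{prop:detect}). We build $k/k_0$ having these local fields as its completions at a set $W$ of primes, and having no $\Zp$-extension unramified outside $W$ (Proposition~\ref{prop:base}). This last condition plays the role of the supply of Minkowski units in \cite{HMR}.

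Finally we choose $t$ close to the local points so that the equations of the hyperplanes take prime values, using Kai's theorem \cite{Kai}. Prime values of linear forms were used in a similar way in \cite{HSW} and \cite{KoymansPagano}. Any solution of one of our embedding problems over $k$ is then the specialization of a solution on the finite list, so it ramifies where it should not. This is the Specialization Theorem of \S\ref{subsec:spec}. For regular $p$ it also gives a proof of Ozaki's theorem with no induction on the group; see \S\ref{subsec:finite}.

\medskip
{\bf Notations}

$\bullet$ We fix a primitive $p$th root of unity $\zeta\in k_0$, put $\lambda=\zeta-1$ and identify $\mu_p$ with $\Zp$. Cohomology has coefficients in $\Zp$ and $h^i=\dim H^i$. For a field $F\supset k_0$ we have $H^1(F)=F^\times/F^{\times p}$, and $\Gal_F$ is the absolute Galois group.

$\bullet$ A \emph{prime} is a finite place. A real place is unramified in an extension if it splits. For a finite set $W$ of primes of a number field $L\supset k_0$, we let $\Psi(L,W)\subset H^1(L)$ be the group of characters unramified at all places outside $W$. The class number of $L$ is $h_L$.

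$\bullet$ A \emph{local field} is a finite extension $F$ of the completion $k_{0,v}$ at a prime $v$, and $I_F\subset\Gal_F$ is its inertia group. We call $F$ \emph{admissible} if $F/k_{0,v}$ is a tower, possibly empty, of $\Zp$-extensions.

$\bullet$ The hyperplanes are $\ell_0=0,\dots,\ell_m=0$. We fix $t_0\in U(k_0)$, which is the image of $y_0$ when $Y$ is given, and a vector $\tau_0\in k_0^{N+1}$ representing it. We scale the linear forms so that $\ell_i(\tau_0)=1$.

$\bullet$ For a homomorphism $\theta$ defined on $\pi_1(U)$ and for $t\in U(F)$, we let $\theta_t$ be its pullback to $\Gal_F$. We call $\theta$ \emph{normalized} if $\theta_{t_0}$ is trivial on $\Gal_{k_0}$. If $\theta$ has finite image and $F$ is a local field or $\mathbb R$, the conjugacy class of $\theta_t$ is a locally constant function of $t$.

$\bullet$ $A\subset H^1(U)$ is the group of normalized characters. Since $\mathrm{Pic}(U)=0$, Kummer theory identifies it with the finite group of functions $\prod\ell_i^{n_i}$ with $\sum n_i=0$, taken modulo $p$th powers.

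\section{Tools for the proof}

\subsection{Cohomological facts}

The first fact is the pro-$p$ form of Stallings' criterion \cite{Stallings}.

\begin{Fact}\label{fact:stallings}
A homomorphism $\varphi:\Gamma'\to\Gamma$ of pro-$p$ groups is an isomorphism if $H^1(\Gamma)\to H^1(\Gamma')$ is bijective and $H^2(\Gamma)\to H^2(\Gamma')$ is injective.
\end{Fact}

\begin{proof}
Injectivity on $H^1$ shows that $\varphi$ is onto. The five-term exact sequence then gives $H^1(\ker\varphi)^\Gamma=0$, so $\ker\varphi=1$.
\end{proof}

\begin{Fact}\label{fact:fp}
If $\X$ is a split model, then $\pip(\X)$ is finitely presented.
\end{Fact}

\begin{proof}
For $i=1,2$ the group $H^i(\pip(\X))$ injects into $H^i(\X)$. Let $f:\X\to\Spec\OO_{k_0}$ be the structure map. The sheaves $R^jf_*\Zp$ are constructible over the open set where $f$ is proper, and also over $\OO_{k_0}[1/p]$ by Deligne's theorem \cite[Th.\ finitude, 1.1]{Deligne}. These two open sets cover $\Spec\OO_{k_0}$. Constructible sheaves on $\Spec\OO_{k_0}$ have finite cohomology groups \cite[II.3]{Milne}, so the Leray spectral sequence shows that $H^i(\X)$ is finite.
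\end{proof}

\begin{Fact}\label{fact:harari}
Let $0\neq\alpha\in H^2(U)$ satisfy $\alpha(t_0)=0$. For infinitely many primes $v$ there is a point $t\in U(k_{0,v})$ with $\alpha(t)\neq0$.
\end{Fact}

\begin{proof}
As $\mathrm{Pic}(U)=0$, we have $H^2(U)=\Br(U)[p]$. The hypotheses show that $\alpha$ does not lie in $\Br(\PP^N_{k_0})=\Br(k_0)$. Harari's theorem \cite[Th\'eor\`eme 2.1.1]{Harari} says that a Brauer class on a dense open subset of a smooth projective variety over a number field, if it does not extend to the whole variety, takes a nonzero value at some local point for infinitely many places.
\end{proof}

\subsection{Base fields with prescribed completions}

The next fact is standard; compare \cite[Fact 3]{HMR}.

\begin{Fact}\label{fact:genus}
Suppose that $p\nmid h_L$ and that $\Psi(L,R)$ has dimension one. Then the $\Zp$-extension $L'/L$ unramified outside $R$ satisfies $p\nmid h_{L'}$.
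\end{Fact}

\begin{proof}
The group $\Gal(\Lp(L')/L)$ has only one quotient of order $p$, so it is procyclic. As $p\nmid h_L$, it is generated by inertia groups, and these have order at most $p$. Hence it has order $p$.
\end{proof}

\begin{prop}\label{prop:base}
Let $F_1,\dots,F_s$, $s\geq1$, be admissible local fields over primes $v_1,\dots,v_s$ of $k_0$, not necessarily distinct. Let $T$ be a finite set of primes of $k_0$ containing no $v_j$. There are a nontrivial tower of $\Zp$-extensions $k/k_0$ and a set $W$ of $s$ distinct primes $w_j\mid v_j$ of $k$ such that
\begin{itemize}
\item $k_{w_j}\simeq F_j$ over $k_{0,v_j}$ for every $j$,
\item $\Psi(k,W)=0$, and in particular $p\nmid h_k$,
\item the primes of $T$ and the real places split completely in $k/k_0$,
\item $[k:k_0]$ is bounded in terms of $k_0$, $s$ and the degrees $[F_j:k_{0,v_j}]$.
\end{itemize}
\end{prop}

\begin{proof}
Let $L\supset k_0$ satisfy $p\nmid h_L$. Let $R$ be the set of primes of $L$ above $p$, $T$ or some $v_j$, and let $W\subset R$. Choose a modulus $\m$, supported on $R$ and the real places, such that every $\alpha\equiv1\pmod\m$ is a $p$th power at all these places. Every character in $H^1(L)$ unramified at the primes outside $R$ factors through the ray class group modulo $\m$. We describe two ways of passing to a $\Zp$-extension $L'/L$ with $p\nmid h_{L'}$. In both, $W'$ consists of one prime of $L'$ above each prime of $W$.

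\smallskip
\underline{First move: shrinking $\Psi$.}
Let $\eta$ generate the $p$-power roots of unity of $L$. If $\Psi(L,W)\neq0$, fix a nonzero element $\psi$ of it. A group is not the union of two proper subgroups, so there is a ray class on which the Kummer character of $\eta$ is nonzero, and on which $\psi$, if present, is also nonzero. Take distinct primes $\q_1,\q_2$ in this class and write $\q_1\q_2^{-1}=(\alpha)$ with $\alpha\equiv1\pmod\m$. The extension $L'=L(\sqrt[p]{\alpha})$ is ramified exactly at $\q_1$ and $\q_2$, and it is split at $R$ and at the real places.

The unit $\eta$ is not a $p$th power modulo $\q_1$, so the reciprocity law applied to $\eta$ gives $\Psi(L,\{\q_1\})=0$. Thus $\Psi(L,\{\q_1,\q_2\})$ has dimension one, and $p\nmid h_{L'}$ by Fact~\ref{fact:genus}.

Let $a\in L'^{\times}$ represent an element of $\Psi(L',W')$, and let $b$ be its norm to $L$. The valuation of $b$ at each prime outside $R$ is divisible by $p$. At a prime of $R$ or a real place, the class of $b$ is the product of the $p$ local classes of $a$. Hence $b\in\Psi(L,W)$, and $b$ is ramified at $w\in W$ exactly when $a$ is ramified at the prime of $W'$ above $w$. As $p\nmid h_{L'}$, the norm is therefore injective on $\Psi(L',W')$. Its image misses $\psi$. Indeed, at the prime above $\q_1$ the element $a$ is a unit times a $p$th power, and the extension is totally and tamely ramified there, so $b$ is a $p$th power in $L_{\q_1}$.

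This move thus preserves all completions at $R$, and it lowers $\dim\Psi$ unless that dimension is already $0$, in which case it stays $0$.

\smallskip
\underline{Second move: enlarging a completion.}
Suppose that $\Psi(L,W)=0$. Let $w\in W$ and let $L_w(\sqrt[p]{b})$ be a $\Zp$-extension of $L_w$. By weak approximation, choose $\alpha\in L^\times$ having the class of $b$ at $w$, and trivial class at the other primes of $R$ and at the real places. Every ray class contains a prime. So after multiplying $\alpha$ by an element congruent to $1$ modulo $\m$, we may assume that the part of $(\alpha)$ prime to $R$ is a prime $\q$. Put $L'=L(\sqrt[p]{\alpha})$. The valuation at $\q$ modulo $p$ is injective on $\Psi(L,W\cup\{\q\})$, so this group has dimension one and $p\nmid h_{L'}$. The completion at $w$ has been enlarged as prescribed, while the other primes of $R$ and the real places split.

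\smallskip
Start with $L=k_0$ and make the first move $s$ times with $W=\emptyset$. We can then choose distinct primes $w_j\mid v_j$, and these form $W$. Make the first move until $\Psi=0$, make the second move once to bring one completion closer to its $F_j$, and repeat. When all the completions are right, make the first move again until $\Psi=0$. At every stage $\Psi(L,W)$ injects into $\bigoplus_{w\in W}H^1(L_w)$, which has dimension at most $\sum_j h^1(F_j)$. This bounds the number of moves.
\end{proof}

\subsection{Prime values of the linear forms}

We use the following consequence of Kai's extension of the Green--Tao--Ziegler theorem to number fields.

\begin{Fact}\label{fact:kai}
Let $L$ be a number field and let $\psi_0,\dots,\psi_m\in\OO_L[X_0,\dots,X_N]$ have degree one, with pairwise linearly independent linear parts. Suppose that no prime of $L$ divides all values of $\prod\psi_i$ on $\OO_L^{N+1}$, and that at each real place the linear parts are simultaneously positive at some point. Then there is a point of $\OO_L^{N+1}$ at which the $\psi_i$ are totally positive and generate distinct prime ideals.
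\end{Fact}

This is \cite[Theorem 1.1]{Kai}, in the general form with sign conditions proved in that paper. Kai gives an asymptotic formula with positive main term. The points at which some value generates a higher power of a prime, or at which two values differ by a unit, contribute negligibly to it.

Let $S$ be a finite set of primes of $k_0$ containing those above $p$. We call $S$ \emph{large} if, for all $v\notin S$, we have $\#\F_v>m+1$ and the $\ell_i$ are $v$-integral and pairwise independent modulo $v$. In this case $\U$ denotes the complement of the hyperplanes in $\PP^N$ over the ring of $S$-integers.

\begin{prop}\label{prop:primes}
Let $S$ be large and let $\Theta$ be a finite set of homomorphisms from $\pi_1(\U)$ to finite $p$-groups. Let $k/k_0$ be finite with $p\nmid h_k$. For each prime $w$ of $k$ above $S$, let $\tau_w\in k_w^{N+1}$ satisfy $\prod_i\ell_i(\tau_w)\neq0$. There are a vector $\tau\in k^{N+1}$, as close as we wish to every $\tau_w$, and distinct primes $\p_0,\dots,\p_m$ of $k$ not above $S$ such that:
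\begin{itemize}
\item[(a)] $\ell_i(\tau)$ is totally positive, has valuation $1$ at $\p_i$, and has valuation divisible by $p$ at every other prime not above $S$;
\item[(b)] if $t\in U(k)$ is the point defined by $\tau$, then for every $\theta\in\Theta$ the homomorphism $\theta_t$ is unramified at all primes not above $S$ other than $\p_0,\dots,\p_m$.
\end{itemize}
\end{prop}

\begin{proof}
Let $e>1$ be a power of $p$ divisible by the orders of all our finite groups. Put $\mathfrak a_i=\prod_{w\mid S}w^{\ord_w\ell_i(\tau_w)}$. As $p\nmid h_k$, there are distinct primes $\q_0,\dots,\q_m$, not above $S$, such that $\mathfrak a_i\q_i^e$ is principal, say equal to $(c_i)$. As $S$ is large, there is an integral vector $\tau_{\q_i}$ over $k_{\q_i}$ at which $\ell_i$ has valuation $e$ and the other forms are units.

Let $\Sigma$ consist of the primes above $S$ and the $\q_i$. By strong approximation, choose $\tau'\in k^{N+1}$ integral outside $\Sigma$ and very close to $\tau_w$ for every $w\in\Sigma$. Choose $M\in\OO_k$ that is a unit outside $\Sigma$ and is highly divisible by every prime of $\Sigma$. The polynomials
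$$\psi_i(X)=c_i^{-1}\ell_i(\tau'+MX)$$
have coefficients in $\OO_k$, and all their values on $\OO_k^{N+1}$ are units at $\Sigma$. No prime $w\notin\Sigma$ divides all values of their product, because $\F_w^{N+1}$ is not a union of $m+1$ hyperplanes.

To control signs, we choose the $\q_i$ in suitable narrow ideal classes when possible, but this is not needed. Kai's theorem allows any signs that are taken simultaneously by the linear parts, as one sees by replacing the positive cone by the corresponding open convex cone. The linear parts of the $c_i\psi_i$ all equal $1$ at $M^{-1}\tau_0$. So there is $X\in\OO_k^{N+1}$ such that the $c_i\psi_i(X)$ are totally positive and the $\psi_i(X)$ generate distinct primes $\p_i$. These lie outside $\Sigma$, and $\tau=\tau'+MX$ satisfies~(a).

At a prime $w$ outside $\Sigma\cup\{\p_0,\dots,\p_m\}$ we have $t\in\U(\OO_w)$, so $\theta_t$ is unramified. At $\q_i$ the point $t$ reduces to a point on the $i$th hyperplane and on no other. By Abhyankar's lemma, over the strict henselization at this point the cover defined by $\theta$ is split by an $e$th root of a local equation of that hyperplane. This equation has valuation $e$ at $t$, so $\theta_t$ is unramified at $\q_i$ as well.
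\end{proof}

\subsection{Detecting ramification on a split model}

In this subsection $\X$ is a split model of $(Y,y_0)$, and $X$ is its generic fibre. Let $\T$ be the set of primes $v\nmid p$ at which $\X_v$ is irreducible. As $X$ is geometrically irreducible, $\T$ contains almost all primes. We write $\varpi$ for a uniformizer at $v$.

\begin{lemm}\label{lem:tame}
Let $X'\to X$ be a finite \'etale Galois $p$-cover in which $y_0$ splits completely. Then it is unramified along $\X_v$ for every $v\in\T$.
\end{lemm}

\begin{proof}
The section $y_0$ meets $\X_v$ at a point $z$. Since $\X$ is regular, it is smooth over $\OO_{k_0}$ at $z$. Let $e$ be the ramification index of the cover along $\X_v$. By Abhyankar's lemma, over the strict henselization at $z$ each component of the cover is obtained by adjoining $\varpi^{1/e}$. The fibre above $y_0$ therefore has ramification index $e$ at $v$, whence $e=1$.
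\end{proof}

\begin{prop}\label{prop:detect}
Let $Y'\to Y$ be a connected finite \'etale Galois $p$-cover in which $y_0$ splits completely, and which does not extend to an \'etale cover of $\X$. For every finite $T\subset\T$ there are a prime $v\notin T$, an admissible field $F/k_{0,v}$ of degree bounded independently of $T$, and a point $y\in Y(F)\cap\X(\OO_F)$ at which the fibre of $Y'$ is ramified.
\end{prop}

\begin{proof}
Let $\X'\to\X$ be the largest subcover of $Y'\to Y$ that is \'etale over $\X$. It is Galois, and the components of its closed fibres satisfy the last condition in the definition of a split model. Since the Galois group is a $p$-group, there is a further subcover of degree $p$ over $\X'$ that is Galois over $Y$. It is given by $\sqrt[p]{g}$ for a rational function $g$ on $\X'$. By purity of the branch locus it ramifies along some prime divisor $D$ of $\X'$.

It suffices to find $y'\in\X'(\OO_F)$ such that $g(y')$ is defined, is nonzero and has ramified class in $H^1(F)$. These conditions are open, so we can then move $y'$ to lie over $Y$.

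\smallskip
\underline{Some such $D$ is horizontal.}
Then $p\nmid\ord_Dg$. Choose a closed point $z$ of the generic fibre of $D$ that is regular on $D$ and lies on no other component of the divisor of $g$. Choose $v\notin T$ such that $\X$ is proper at $v$ and the residue field of $z$ embeds in $F=k_{0,v}$. A local equation of $D$ is part of a system of analytic coordinates at $z$, so it takes every sufficiently large valuation at $F$-points near $z$. At one of these points the valuation of $g$ is prime to $p$, and the point is integral by properness.

\smallskip
We may now assume that the cover given by $\sqrt[p]{g}$ is \'etale over $X$. Then $D$ lies above a prime $v$, and $v\notin\T$ by Lemma~\ref{lem:tame}. The remaining choices do not depend on $T$. By the Lang--Weil estimate, every dense open subset of $D$ has a closed point whose degree over $\F_v$ is a power of $p$.

\smallskip
\underline{$D$ is vertical and $p\nmid\ord_Dg$.}
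Choose such a point $z$ that is regular on $D$ and lies on no other component of the fibre or of the divisor of $g$. Let $u_0,\dots,u_N$ be regular parameters at $z$, with $u_0$ an equation of $D$. The quotient of the completed local ring by $(u_1,\dots,u_N)$ is the ring of integers of a local field $F$, with uniformizer $u_0$. The residue degree of $F/k_{0,v}$ is a power of $p$. Its ramification index is the multiplicity of $D$, which is a power of $p$ and equals $1$ if $v\mid p$. So $F/k_{0,v}$ is tame, and it is admissible because $\mu_p\subset k_0$. At the resulting point $y'$, the valuation of $g(y')$ is $\ord_Dg$.

\smallskip
\underline{$D$ is vertical and $p\mid\ord_Dg$.}
Now $v\mid p$, and $\varpi$ is a uniformizer of the local ring of $D$. Put $e'=\ord_v(\lambda^p)$, a multiple of $p$. Multiply $g$ by a $p$th power so that it is a unit along $D$. We always have $\ord_D(g-1)<e'$, since the $p$th root of $1+\lambda^ph$, with $h$ integral, generates an unramified extension. So we may also arrange that $j=\ord_D(g-1)\geq 0$ is as large as possible. Write $g=1+\varpi^jh$, and let $\bar h\neq 0$ be the restriction of $h$ to $D$.

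If $p\mid j$, then $\bar h$ is not a $p$th power. Indeed, if $\bar h=\bar b^p$, then dividing $g$ by $(1+\varpi^{j/p}b)^p$ would increase $j$, as $j<e'$. Hence $d\bar h\neq0$ in this case.

Choose a closed point $z\in D$ of $p$-power degree at which $\X'$ is smooth, $g$ and $h$ are units, and $d\bar h\neq0$ if $p\mid j$. Let $F/k_{0,v}$ be the unramified extension with the residue field of $z$. Recall that the class of $1+\varpi^iu$ in $H^1(F)$ is ramified when $u$ is a unit, $0<i<e'$ and $p\nmid i$. So if $p\nmid j$, any lift $y'\in\X'(\OO_F)$ of $z$ will do. If $p\mid j$, smoothness and $d\bar h(z)\neq0$ give two lifts $y',y''$ such that $h(y')-h(y'')$ has valuation $1$. Then
$$g(y')/g(y'')=1+\varpi^{j+1}u$$
with $u$ a unit, where $p\nmid j+1$ and $j+1<e'$. This quotient is ramified, so one of $g(y')$ and $g(y'')$ is ramified.
\end{proof}

\section{Obstructing the embedding problems}

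\subsection{The Specialization Theorem}\label{subsec:spec}

Let $\rho:\pi_1(U)\twoheadrightarrow\Gamma$ be a normalized homomorphism onto a pro-$p$ group, and let $G\subset\Gamma$ be an open normal subgroup. Suppose that for each local field $F$ we are given an open subset of $U(F)$, whose elements we call \emph{good}, such that
$$\rho_t(I_F)\cap G=1\quad\text{for every good } t\in U(F).$$
Let $\T$ be a set of primes of $k_0$. We make three hypotheses.
\begin{itemize}
\item[(H1)] $\Gamma$ is finitely presented.
\item[(H2)] The point $t_0$ is good over every local field. For almost all $v$, every point of $U$ over every finite extension of $k_{0,v}$ is good.
\item[(H3)] Let $\theta$ be a normalized homomorphism from $\pi_1(U)$ to a finite $p$-group that does not factor through $\rho$. For every finite $T\subset\T$ there are a prime $v\notin T$, an admissible field $F/k_{0,v}$ of degree bounded independently of $T$, and a good point $t\in U(F)$ such that $\rho_t$ is unramified and $\theta_t$ is ramified.
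\end{itemize}

\begin{Theorem}\label{thm:spec}
Assume {\rm (H1)--(H3)}, and let $T\subset\T$ be finite. There are a nontrivial extension $k/k_0$, of degree bounded independently of $T$, and a point $t\in U(k)$, good at every prime, with the following properties. Let $K$ be the fixed field of $\rho_t^{-1}(G)$.
\begin{itemize}
\item $\rho_t$ induces an isomorphism $\Gal(\Lp(K)/k)\simeq\Gamma$, and hence $\Gal(\Lp(K)/K)\simeq G$.
\item The primes of $T$ and the real places split completely in $K/k_0$, and $t$ is as close as we wish to $t_0$ at the primes above $T$.
\end{itemize}
\end{Theorem}

\begin{proof}
\underline{The test points.}
By (H1) the group $H^2(\Gamma)$ is finite. Choose a finite quotient $Q$ of $\Gamma$ such that $\Gamma\to\Gamma/G$ factors through $Q$ and $H^2(Q)\to H^2(\Gamma)$ is onto. Let $\bar\rho:\pi_1(U)\to Q$ be induced by $\rho$. For each nonzero $\varepsilon\in H^2(\Gamma)$ choose a central extension
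\begin{equation}\label{eq:embedding}
1\to\Zp\to Q_\varepsilon\to Q\to1
\end{equation}
whose class inflates to $\varepsilon$. Let $\alpha_\varepsilon\in H^2(U)$ be the pullback of this class by $\bar\rho$. As $\rho$ is normalized, $\alpha_\varepsilon(t_0)=0$.

If $\alpha_\varepsilon=0$, then $\bar\rho$ lifts to $Q_\varepsilon$, because $H^2(\pi_1(U))$ injects into $H^2(U)$. Twisting by a character of $\Gal_{k_0}$ makes the lift normalized. The normalized lifts are permuted simply transitively by the finite group $A$. None of them factors through $\rho$, since $\varepsilon\neq0$. Let $\Theta$ be the finite set consisting of all these lifts, for all such $\varepsilon$, together with the elements of $A$ that do not factor through $\rho$.

We now list finitely many admissible fields, none of them above $T$, each with a good test point and a vector representing it.
\begin{itemize}
\item For each $\varepsilon$ with $\alpha_\varepsilon\neq0$, take a good point at which $\alpha_\varepsilon$ is nonzero. It exists over some $k_{0,v}$ by Fact~\ref{fact:harari} and (H2).
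\item For each $\theta\in\Theta$, take the point given by (H3).
\item Over one further field $k_{0,v}$ with $v\nmid p$, take the point $t_0$, represented by the vector $\varpi\tau_0$, where $\varpi$ is a uniformizer.
\end{itemize}
Apply Proposition~\ref{prop:base} to this list. We obtain a field $k$, of degree bounded independently of $T$, and a set $W$ of primes with $\Psi(k,W)=0$. We call these primes $w_\varepsilon$, $w_\theta$ and $w_0$ respectively.

\smallskip
\underline{The global point.}
Choose a large set $S$ that contains $T$, the primes below $W$ and the exceptions in (H2), and such that $\bar\rho$ and all $\theta\in\Theta$ factor through $\pi_1(\U)$. Apply Proposition~\ref{prop:primes} to $\Theta\cup\{\bar\rho\}$, using the test vectors at the primes of $W$ and the vector $\tau_0$ at the other primes above $S$. We obtain $\tau$, $t$ and $\p_0,\dots,\p_m$. We make the approximation so close that at each prime above $S$ the point $t$ is good, and the local classes of $\bar\rho_t$, of the $\theta_t$ and of the $\ell_i(\tau)$ are those of the vector being approximated. By (H2), $t$ is then good at every prime.

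At a real place all the $\ell_i(\tau)$ are positive, so the segment from $\tau_0$ to $\tau$ joins $t_0$ to $t$ in $U(\mathbb R)$. Hence $\rho_t$ and the $\theta_t$ are trivial there. Put
$$B=(W\smallsetminus\{w_0\})\cup\{\p_0,\dots,\p_m\}.$$
We have arranged that:
\begin{itemize}
\item[(i)] $K/k$ and all the $\theta_t$ are unramified outside $B$, and $K/k$ is split above $T$;
\item[(ii)] at $w_\theta$ the extension $K/k$ is unramified and $\theta_t$ is ramified;
\item[(iii)] if $\alpha_\varepsilon\neq0$, then $\alpha_\varepsilon(t)\neq0$ in $H^2(k)$, as one sees at $w_\varepsilon$;
\item[(iv)] the class of $\ell_i(\tau)$ lies in $\Psi(k,W\cup\{\p_i\})$ and has valuation $1$ at $\p_i$ and at $w_0$.
\end{itemize}

\begin{Claim}
The map $g\mapsto g(t)$ is an isomorphism from $A$ onto $\Psi(k,B)$.
\end{Claim}

By (iv) the map is injective and takes values in $\Psi(k,B)$. Let $a\in k^\times$ represent an element of $\Psi(k,B)$, and put $n_i=\ord_{\p_i}(a)$. Then $a\prod\ell_i(\tau)^{-n_i}$ lies in $\Psi(k,W)$, which is zero. Taking valuations at $w_0$ gives $\sum n_i\equiv0\pmod p$. After changing $n_0$ by a multiple of $p$, we get $a=g(t)$ with $g=\prod\ell_i^{n_i}\in A$. This proves the Claim.

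\smallskip
The point $t$ is good at every prime, and $\rho_t$ is trivial at the real places. So $\rho_t$ is everywhere unramified on $\Gal_K$, and it induces a homomorphism
$$\varphi:\Gamma':=\Gal(\Lp(K)/k)\longrightarrow\Gamma.$$
Every homomorphism defined on $\Gamma'$ is unramified wherever $K/k$ is. We check the two conditions of Fact~\ref{fact:stallings}.

\smallskip
\underline{Generators.}
We have $H^1(\Gamma)\subset A$ and, by (i), $H^1(\Gamma')\subset\Psi(k,B)$. The Claim shows that $\varphi$ is injective on $H^1$, and that every element of $H^1(\Gamma')$ equals $g(t)$ for some $g\in A$. If $g$ were not in $H^1(\Gamma)$, it would belong to $\Theta$. By (ii), $g(t)$ would then ramify at a prime where $K/k$ does not, which is impossible. So $\varphi$ is bijective on $H^1$.

\smallskip
\underline{Relations.}
Suppose that $\varphi^*\varepsilon=0$ for some nonzero $\varepsilon\in H^2(\Gamma)$. Then the embedding problem~\eqref{eq:embedding} has a solution $\sigma:\Gamma'\to Q_\varepsilon$ lifting $\bar\rho_t$. In particular $\alpha_\varepsilon(t)=0$, so $\alpha_\varepsilon=0$ by (iii).

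Let $\theta\in\Theta$ be a normalized lift of $\bar\rho$ to $Q_\varepsilon$. The two lifts $\sigma$ and $\theta_t$ of $\bar\rho_t$ differ by a character of $\Gal_k$, and this character lies in $\Psi(k,B)$ by (i). By the Claim it equals $g(t)$ for some $g\in A$. Thus $\sigma=\theta'_t$, where $\theta'\in\Theta$ is the twist of $\theta$ by $g$. By (ii), $\sigma$ ramifies at $w_{\theta'}$ although $K/k$ does not. This contradiction shows that $\varphi$ is injective on $H^2$, so $\varphi$ is an isomorphism.
\end{proof}

\subsection{Fundamental groups of split models}

We now prove Theorem~A.

\begin{proof}
Put $G=\pip(\X)$. As $\X$ is normal, $\pi_1(Y)\to G$ is onto. As $\Delta$ acts on $\X$, the kernel is normal in $\pi_1(U)$. Let $\rho:\pi_1(U)\to\Gamma$ be the quotient by this kernel, so that $\Gamma/G=\Delta$. The homomorphism $\rho_{t_0}$ is induced by the section $y_0$. It therefore factors through $\pip(\Spec\OO_{k_0})$, which is trivial by our hypothesis on the narrow class number. So $\rho$ is normalized.

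For $t\in U(F)$, let $F'/F$ be the field of definition of the points of $Y$ above $t$. Call $t$ good if these points lie in $\X(\OO_{F'})$. This is an open condition, and it implies that $\rho_t(I_F)\cap G=\rho_t(I_{F'})$ is trivial. Let $\T$ be the set of primes $v\nmid p$ at which $\X_v$ is irreducible.

Hypothesis (H1) follows from Fact~\ref{fact:fp}, since $G$ is open in $\Gamma$. Hypothesis (H2) holds because $y_0$ and its translates by $\Delta$ are sections, and $\X$ is proper at almost all primes. For (H3), apply Proposition~\ref{prop:detect} to the connected cover of $Y$ cut out by $\theta$, and take for $t$ the image of the point $y$ found there.

Let $k$, $t$ and $K$ be given by Theorem~\ref{thm:spec}. A point of $Y(K)$ above $t$ is integral at every prime, so it extends to $x\in\X(\OO_K)$. This point induces the isomorphism $\Gal(\Lp(K)/K)\simeq G$.

Let $w$ be a prime of $K$ above $v\in T$, so that $K_w=k_{0,v}$. As $t$ is close to $t_0$ at $w$, we have $x\equiv\delta(y_0)\pmod w$ for some $\delta\in\Delta$. The image in $G$ of the Frobenius at $w$ is the Frobenius of this point of $\X(\F_v)$. The point lies on the section $\delta(y_0)$, and $\pip(\Spec\OO_{k_0})=1$, so this Frobenius is trivial. Since $x$ induces an isomorphism, $w$ splits completely in $\Lp(K)$.

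Finally, suppose that finitely many fields have been constructed, and let $M/k_0$ be a finite Galois extension containing them. Add to $T$ primes of $\T$ whose Frobenius classes exhaust $\Gal(M/k_0)$. These primes split completely in the Galois closure of the next field $K$, so $K$ is linearly disjoint from $M$ over $k_0$. As $K\neq k_0$, we obtain infinitely many fields, pairwise linearly disjoint over $k_0$.
\end{proof}

\subsection{Finite groups}\label{subsec:finite}

We explain why Theorem~\ref{thm:spec} contains Ozaki's theorem when $p$ is regular. This is not used later.

Let $H$ be a finite $p$-group. By \cite{NN}, it embeds in the commutator subgroup of a finite $p$-group $\Gamma$ with two generators $a,b$. Replace $\Gamma$ by the subgroup of $\Gamma\times(\Z/p^r)^2$ generated by $(a,1,0)$ and $(b,0,1)$, with $r$ large. Then $G=[\Gamma,\Gamma]$ is unchanged, and it meets $\langle a\rangle$, $\langle b\rangle$ and $\langle ab\rangle$ trivially.

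Take $U=\PP^1\smallsetminus\{0,1,\infty\}$ and $t_0=\zeta$. Map its geometric pro-$p$ fundamental group onto $\Gamma$, sending the standard inertia generators to $a$, $b$ and $(ab)^{-1}$. The group $\Gal_{\Q(\mu_p)}$ acts on this fundamental group through a pro-$p$ group unramified outside $p$ and $\infty$. So we can choose a finite Galois $p$-extension $k_0/\Q(\mu_p)$, unramified outside $p$ and $\infty$, such that $\Gal_{k_0}$ fixes the surjection and $\zeta$ and $1-\zeta$ are $p$th powers in $k_0$. This field is totally imaginary. Its class number is prime to $p$, because it is a Galois $p$-extension of $\Q(\mu_p)$, or of $\Q(i)$ when $p=2$, in which only one prime ramifies. We obtain a normalized $\rho:\pi_1(U)\twoheadrightarrow\Gamma$.

Call $t$ good if $\rho_t(I_F)\cap G=1$, and take $\T=\emptyset$. Hypothesis (H1) is clear. For almost all $v$, Abhyankar's lemma shows that $\rho_t(I_F)$ is conjugate into one of our three cyclic subgroups, and (H2) follows.

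Let $\theta$ be as in (H3), and let $Q'$ be the image of $(\rho,\theta)$. Let $v\mid p$ and $t=1-\varpi\in U(k_{0,v})$. No nontrivial combination of the classes of $t$ and $1-t$ is unramified. So inertia surjects onto the Frattini quotient of $Q'$, and hence onto $Q'$. Over the admissible field $F$ cut out by $\rho_t$, the map $\rho_t$ is trivial while $\theta_t$ is still ramified. This proves (H3).

By Theorem~\ref{thm:spec}, $G$ is the $p$-class tower group of a number field $K$. Then $H$ is the $p$-class tower group of $\Lp(K)^H$.

\section{An infinite tower with split primes}

\subsection{The surface}

Let $n\geq p$ be a power of $p$. Put $P=p^2n$ and $c=P/\lambda^p\in\OO_{k_0}$. For $1\leq i\leq n$ define functions on $\PP^1$ by
$$u_i=\frac{c}{t-i},\qquad f_i=\frac{t-i+P}{t-i}=1+\lambda^pu_i.$$
Let $U$ be the complement of the $2n$ points $i$ and $i-P$. Let $Y\to U$ be the $\Zp$-cover
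$$y^p=f_1f_2\cdots f_n,$$
and let $y_0$ be the point $t=\infty$, $y=1$. The smooth completion $X$ of $Y$ has genus $\gamma=(p-1)(n-1)$.

We modify $\PP^1_{\OO_{k_0}}$ in two ways. Away from $p$, we remove the finitely many closed points that lie on two or more of the $2n$ sections $t=i$, $t=i-P$. At each $v\mid p$, we repeatedly blow up the points where the sections $t=i$ meet the fibre, until the fibre has one component for each disc
$$\{\ord_v(t-i)\geq r\},\qquad 1\leq i\leq n,\quad 0\leq r\leq\ord_v(c).$$
Call the result $\cP$. It is regular, and for $v\mid p$ its fibre is a tree of projective lines of multiplicity one with rational nodes. Let $\X$ be the normalization of $\cP$ in the function field of $Y$. Let $\ZZ$ be its normalization in $k_0(t,\sqrt[p]{f_1},\dots,\sqrt[p]{f_n})$.

\begin{prop}\label{prop:model}
The scheme $\X$ is a split model of $(Y,y_0)$. Moreover:
\begin{itemize}
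\item[(a)] $\ZZ\to\X$ is a connected \'etale cover with group $(\Zp)^{n-1}$;
\item[(b)] for $v\nmid p$, the fibre $\X_v$ is smooth and geometrically irreducible;
\item[(c)] for $v\mid p$, the fibre $\X_v$ is a connected reduced union of copies of $\PP^1_{\F_v}$ meeting at $\F_v$-rational points.
\end{itemize}
\end{prop}

\begin{proof}
The group $(\Zp)^n$ acts on $\ZZ$, and $\X=\ZZ/C$, where $C$ is the subgroup of vectors with sum zero. We show that at each closed point $\ZZ$ is regular and the inertia group is either trivial or one of the $n$ coordinate subgroups. Since $C$ meets these subgroups trivially, it follows that (a) holds and that $\X$ is regular.

\smallskip
\underline{Primes $v\nmid p$.}
A point of $\cP_v$ lies on at most one of the $2n$ sections. Near it, either all the $f_i$ are units, or one of them has a simple zero or pole along that section and the others are units. So $\ZZ$ is smooth over $\OO_{k_0}[1/p]$, with inertia groups as claimed.

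Let $\ell\neq p$ be the residue characteristic of $v$. Count the integers of $[1,n]$ in each class modulo $\ell$. As $\ell\nmid n$, this counting function takes exactly two consecutive values. It is not invariant under translation by $P$, because $P$ generates $\Z/\ell$. Hence the reduction of $f_1\cdots f_n$ has a simple zero or pole, which gives the irreducibility in (b).

\smallskip
\underline{Primes $v\mid p$.}
For $i\neq j$ we have $\ord_v(i-j)<\ord_v(n)\leq\ord_v(c)$. So the $n$ smallest discs give distinct components $D_1,\dots,D_n$ of $\cP_v$. The function $u_i$ is a coordinate on $D_i$, vanishes along all other components, and has the section $t=i$ as its polar divisor. This section meets the fibre at a smooth point $z_i\in D_i$. Thus $u_i$ is a morphism from $\cP$ to $\PP^1$ over $\OO_v$. It is a local isomorphism at $z_i$, and $z_i$ is the only point of the fibre sent to $\infty$.

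As in \cite{SOS}, substitute $\sqrt[p]{f_i}=1+\lambda\xi$. The equation becomes
$$u_i=\Phi(\xi),\qquad \Phi(\xi)=\frac{(1+\lambda\xi)^p-1}{\lambda^p}\equiv\xi^p-\xi\pmod\lambda.$$
The polynomial $\Phi$ is monic and integral. It defines a finite flat map $\PP^1\to\PP^1$ over $\OO_v$, which is \'etale at all points of the closed fibre except $\infty$. The pullback of $\Phi$ by $u_i$ is therefore \'etale above $\cP_v\smallsetminus\{z_i\}$, and it is smooth over $\OO_v$ above $z_i$. The $z_i$ are distinct, so the fibre product of these $n$ pullbacks is regular. It therefore equals $\ZZ$ over $\OO_v$, and its inertia groups are as claimed.

Above $D_i$, the fibre $\ZZ_v$ consists of $p^{n-1}$ disjoint copies of the $\xi$-line, each stabilized by the $i$th coordinate subgroup. Above any other component it consists of $p^n$ disjoint copies of that component. In both cases $C$ permutes the copies freely. All the $u_i$ vanish at the nodes of $\cP_v$, so the points above the nodes are rational. The fibre $\X_v$ is connected by Zariski's connectedness theorem, and (c) follows.

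\smallskip
The section $t=\infty$ avoids the points we removed, so $y_0$ extends to a section of $\X$. The remaining conditions in the definition of a split model are now clear.
\end{proof}

\subsection{Counting relations}

\begin{prop}\label{prop:infinite}
If $n$ is large enough, then $G=\pip(\X)$ is infinite.
\end{prop}

\begin{proof}
Let $S$ be the set of primes of $k_0$ above prime numbers at most $P+n$. Then $\#S=O(n/\log n)$, and $\X$ is smooth and proper outside $S$. Here and below the implied constants depend only on $k_0$ and $p$.

Let $\Pi=\pip(X_{\overline{\Q}},y_0)$. It has a presentation with $2\gamma$ generators $x_j$ and one relation. The point $y_0$ gives an action of $\Gal_{k_0}$ on $\Pi$, which is unramified at the primes outside $S$ \cite[Expos\'e X]{SGA1}.

This action factors through a pro-$p$ group. Indeed, the branch points are rational and $\mu_p\subset k_0$, so $\Gal_{k_0}$ acts trivially on the Frattini quotient of $\pip(U_{\overline{\Q}},t_0)$. It therefore acts on $\pip(U_{\overline{\Q}},t_0)$ through a pro-$p$ group, and $\Pi$ is an equivariant quotient of a subgroup of index $p$.

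The Galois group of the maximal pro-$p$ extension of $k_0$ unramified outside $S$ and $\infty$ has generator rank equal to the dimension of the $S$-units modulo $p$th powers. So the image of $\Gal_{k_0}$ in $\mathrm{Aut}(\Pi)$ is generated by $O(n/\log n)$ elements $\sigma_i$. Let $G_0$ be the quotient of $\Pi$ by the relations $\sigma_i(x_j)=x_j$. It is the largest quotient on which $\Gal_{k_0}$ acts trivially. Equivalently, it classifies the \'etale Galois $p$-covers of $X$ in which $y_0$ splits completely.

The section $y_0$ splits completely in every \'etale Galois $p$-cover of $\X$, so $G$ is a quotient of $G_0$. By Lemma~\ref{lem:tame} and Proposition~\ref{prop:model}(b), the covers classified by $G_0$ are unramified along $\X_v$ for all $v\nmid p$. It remains to impose the conditions above $p$.

Let $v\mid p$, and let $\OO^{\rm nr}$ be the strict henselization of $\OO_v$, with fraction field $F^{\rm nr}$. By properness,
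$$\Pi_v:=\pip(\X_{\OO^{\rm nr}})=\pip(\X_{\overline{\F}_v}).$$
This group is free, since Artin--Schreier theory gives $H^2(\X_{\overline{\F}_v})=0$. The map from $\pi_1(X_{F^{\rm nr}})=\pi_1(X_{\overline{\Q}})\rtimes\Gal_{F^{\rm nr}}$ to $\Pi_v$ is onto, and it kills the second factor because $y_0$ is a section. So $\Pi\to\Pi_v$ is onto. As $\Pi_v$ is free, this surjection splits. If $r$ is the resulting retraction of $\Pi$, the kernel $N_v$ is normally generated by the $2\gamma$ elements $x_j^{-1}r(x_j)$. A cover classified by $G_0$ is unramified along $\X_v$ exactly when $N_v$ dies in its Galois group.

By purity, $G$ is the quotient of $G_0$ by the images of the $N_v$ for $v\mid p$. Counting the relations we have used,
$$h^2(G)\leq1+2\gamma\cdot O(n/\log n)+2\gamma\,[k_0:\Q]=O(n^2/\log n).$$
On the other hand $h^1(G)\geq n-1$ by Proposition~\ref{prop:model}(a). A nontrivial finite $p$-group satisfies the Golod--Shafarevich inequality $h^2>(h^1)^2/4$, so $G$ is infinite for large $n$.
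\end{proof}

We now prove Theorem~B and the two Corollaries of the Introduction.

\begin{proof}[Proof of Theorem B]
Fix $n$ as in Proposition~\ref{prop:infinite}, and let $G=\pip(\X)$. By Proposition~\ref{prop:model}(b) we may apply Theorem~A to the primes of $T$ not above $p$. This gives every assertion except the splitting of the primes above $p$.

Let $v\mid p$ and consider a finite \'etale Galois $p$-cover of $\X$. It splits over the section $y_0$, hence over one rational point of $\X_v$. A finite \'etale cover of $\PP^1_{\F_v}$ is constant, so if it splits over one rational point it is trivial. By Proposition~\ref{prop:model}(c), the splitting propagates from component to component, and the cover is trivial over all of $\X_v$. Thus every closed point of $\X_v$ has trivial Frobenius in $G$. Since $x$ induces an isomorphism $\Gal(\Lp(K)/K)\simeq G$, every prime of $K$ above $v$ splits completely in $\Lp(K)$.
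\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Take $p=2$ and $k_0=\Q$ in Theorem~B. The fields constructed in the proof of Theorem~A are pairwise linearly disjoint. Their degrees are bounded, so infinitely many of them have the same degree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pure}]
The Frobenius elements above $p$ are trivial. Let $w$ be a prime of $K$ above $v\nmid p$. Its Frobenius in $G$ is a power of the Frobenius of a closed point of the smooth geometrically connected curve $\X_v$. The given representation defines a lisse $\overline{\Q}_p$-sheaf on this curve, whose Frobenius at the rational point $y_0\bmod v$ is trivial. By class field theory, the determinant of each irreducible constituent then has finite order. Lafforgue's theorem \cite[Th\'eor\`eme VII.6]{Lafforgue} says that the Frobenius eigenvalues of such an irreducible sheaf are algebraic numbers all of whose complex absolute values equal $1$.
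\end{proof}

\end{document}
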